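# Limit Experiments for Quantum States with Weak Principal Components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inference on a $d$-dimensional quantum state from $n$ identical copies when nothing is known about its rank or spectrum. Quantum local asymptotic normality breaks down here, because some principal components may have eigenvalues as small as $1/n$. We let the spectrum drift with $n$ and determine the limit of the local experiments, in the quantum Le Cam distance, in every resulting regime. The limit is the product of a Gaussian shift and a noncommutative Poisson experiment. At a state whose smallest positive eigenvalue is $\mu$, the approximation error is $O((n\mu)^{-1/4})$, whatever the other eigenvalues are. This uniformity gives access to worst-case risks over the whole state space. For the relative entropy loss, we prove that the minimax risk of tomography is asymptotic to $\lfloor d^2/4\rfloor(\log n)/n$. For the squared Bures distance, we prove that $n$ times the minimax risk converges, that nearly pure states are least favourable, and that the limit is $d-1$ plus the minimax risk of a Poisson experiment. The resolution of two optical sources serves as an illustration.

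**MSC:** Primary 62B15, 81P50; secondary 62C20.

**Keywords:** Le Cam distance, minimax risk, Poisson states, quantum tomography, weak identifiability.

## 1. Introduction

In quantum statistics, as in classical statistics, asymptotic optimality is usually established by replacing the experiment at hand with a simpler one. The data are $n$ copies of a system in an unknown state $\rho$, that is, a positive semidefinite $d\times d$ matrix with unit trace. Any joint measurement on $\rho^{\otimes n}$ is allowed. Local asymptotic normality says that, near a suitable state, physical operations convert $\rho^{\otimes n}$ into a Gaussian state with unknown mean, and back, with vanishing error.

This two-way approximation was proved for qubits by Guţă and Kahn (2006) and Guţă, Janssens and Kahn (2008), and for full-rank states with distinct eigenvalues by Kahn and Guţă (2009). Butucea, Guţă and Nussbaum (2018) treated pure states. Lahiry and Nussbaum (2024) treated states of known rank with distinct positive eigenvalues. Recent uses of such conversions include Fei and Wang (2026) and Yamaguchi and Tajima (2026). Weaker notions of local asymptotic normality, which tolerate multiple eigenvalues, are developed in Guţă and Jenčová (2007), Fujiwara and Yamagata (2023) and Karmakar, Lahiry and Yamagata (2026). In all these works the limit is Gaussian.

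The present paper is about states whose rank is not known. This is the usual situation, since a device meant to produce a low-rank state also produces a few small eigenvalues. The quantum Fisher information is discontinuous where the rank changes (Šafránek, 2017; Seveso et al., 2020), and, to our knowledge, the limit experiment at such points has not been identified. Tsang (2021) introduced Poisson states to describe a rare component added to a known background. Here the background is unknown, and so is the subspace in which the rare component lives.

The same gap is an obstacle to sharp worst-case results, since a supremum over all states includes states that approach the boundary at every speed. The minimax problem for relative entropy was studied by Ferrie and Blume-Kohout (2016). For qubits, Acharya and Guţă (2018) showed that the optimal order is $(\log n)/n$. For the squared Bures distance, they obtained upper and lower bounds of order $1/n$ and related the optimal constant to a binomial problem. In general dimension, the sample complexity is known up to constants for the Bures distance (see Pelecanos et al., 2025) and up to logarithms for relative entropy (Flammia and O'Donnell, 2024).

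The idea of classifying limit experiments along drifting spectra comes from the work of Paindaveine, Remy and Verdebout (2020) on sign tests for a principal direction of an elliptical distribution. They let the spectrum depend on $n$ and rescale the perturbation of the eigenvector according to its degree of identifiability, so that the matrix itself moves at the usual rate. A single matrix-valued central sequence then yields the limit experiment of each regime, and a procedure that is valid in all of them. We carry out such a classification for density matrices. The Bures distance plays a role similar to their rescaling. The new regime is the one in which the eigenvalues themselves, and not only their gaps, are small.

We show that every sequence of states has a subsequence along which the local experiments converge to the product of a Gaussian shift and a quantum Poisson experiment. The Poisson factor carries the components with eigenvalues of order $1/n$. The result follows from a finite-sample bound that involves no eigenvalue gap. We use it to find the exact asymptotic minimax risk for relative entropy in every dimension, and to identify the one for the Bures distance with the value of a Poisson problem.

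Section 2 defines the local experiments and states the limit theorems. Section 3 describes the estimators they suggest and gives the local minimax risk. Section 4 turns to minimax risks over all states. Section 5 contains the optical illustration and Section 6 some closing remarks. The proofs occupy three appendices.

## 2. Limits of quantum i.i.d. experiments

For matrices, write $\langle X,Y\rangle=\operatorname{tr}X^*Y$. Let $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ be the Hilbert–Schmidt, trace and operator norms. The Bures distance between positive semidefinite matrices is
$$
d_B(\sigma,\sigma')=\min_{U\text{ unitary}}\|\sqrt\sigma-\sqrt{\sigma'}\,U\| .
$$
For nearby states, $d_B^2$ is equivalent to the infidelity. Let $\mathcal B_n(\sigma,R)$ be the set of states within Bures distance $R/\sqrt n$ of $\sigma$.

An experiment is a family $(\varphi_h)$ of normal states on a von Neumann algebra. A channel is the predual of a normal, unital, completely positive map. The Le Cam distance $\Delta$ between $(\varphi_h)$ and $(\varphi'_h)$ is the larger of $\inf_T\sup_h\|T\varphi_h-\varphi_h'\|_1$ and $\inf_S\sup_h\|\varphi_h-S\varphi_h'\|_1$, where the infima are over channels. It controls the difference between attainable risks for every bounded loss.

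Fix a state $\rho=\operatorname{diag}(\mu_1,\dots,\mu_d)$ with $\mu_1\ge\dots\ge\mu_r>0$ and $\mu_j=0$ for $j>r$. Put $\Psi=\sqrt\rho$, $\psi=\operatorname{diag}(\sqrt{\mu_1},\dots,\sqrt{\mu_r})$ and
$$
\mathcal K=\{A\psi:\ A=A^*\in\mathbb C^{r\times r},\ \operatorname{tr}A\psi^2=0\}.
$$
The local parameter is $h=(g,z,\tau)$, with $g\in\mathcal K$, $z\in\mathbb C^{(d-r)\times r}$, and $\tau$ positive semidefinite of order $d-r$. Set $|h|^2=\|g\|^2+\|z\|^2+\operatorname{tr}\tau$ and
$$
H=\begin{pmatrix}g&0\\ z&\sqrt\tau\end{pmatrix},\qquad
X_h=\frac{\Psi+H/\sqrt n}{\sqrt{1+|h|^2/n}},\qquad \rho_h=X_hX_h^*. \tag{2.1}
$$
The local experiment is $\mathcal E_n(\rho,R)=(\rho_h^{\otimes n}:|h|\le R)$. For $n\ge R^2$, every state in $\mathcal B_n(\rho,R)$, of whatever rank, equals some $\rho_h$ with $|h|\le2R$ (Lemma B.1).

Let $\mathcal I=\{(i,j):i\le r,\ i<j\le d\}$, and index the rows of $z$ by $r+1,\dots,d$. For $g=A\psi$, introduce the coordinates
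$$
x_i=\sqrt{\mu_i}\,A_{ii},\qquad
\zeta_{ij}=\sqrt{\mu_i+\mu_j}\,A_{ji}\ \ (j\le r),\qquad
\zeta_{ij}=z_{ji}\ \ (j>r).
$$
The vector $x$ lies in the hyperplane $\sum_i\sqrt{\mu_i}\,x_i=0$, which we identify isometrically with $\mathbb R^{r-1}$. We have $\|g\|^2+\|z\|^2=\|x\|^2+\sum_{\mathcal I}|\zeta_{ij}|^2$. For bounded $h$ and $(i,j)\in\mathcal I$,
$$
(\rho_h)_{ji}=\sqrt{(\mu_i+\mu_j)/n}\;\zeta_{ij}+O(1/n). \tag{2.2}
$$
To first order, $\zeta_{ij}$ thus rotates the $i$th and $j$th principal directions by an angle of order $\sqrt{\mu_i+\mu_j}/(\sqrt n(\mu_i-\mu_j))$. This is the counterpart of the identifiability-dependent rate of Paindaveine, Remy and Verdebout (2020). Unlike the angle, $\zeta_{ij}$ remains meaningful when the gap closes.

Two families of states appear in the limit. Let $\mathcal{CN}(\zeta,v)$ be the circular complex normal law with mean $\zeta$ and variance $v$. For $0<s\le1$, let $\mathsf T_s(\zeta)$ be the state of one oscillator obtained by drawing $Y\sim\mathcal{CN}(\zeta,(1-s)/2)$ and preparing the coherent state with amplitude $Y/\sqrt s$. This is a displaced thermal state, and it is pure when $s=1$. Heterodyne measurement, followed by multiplication by $\sqrt s$, produces an outcome with law
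$$
\mathcal{CN}\big(\zeta,(1+s)/2\big). \tag{2.3}
$$
Let $\mathsf T_0(\zeta)$ be the classical law (2.3) with $s=0$. The second family consists of the Poisson states of Tsang (2021),
$$
\mathsf P(\tau)=e^{-\operatorname{tr}\tau}\bigoplus_{m\ge0}\frac{\tau^{\otimes m}}{m!}.
$$
Such a state consists of a Poisson$(\operatorname{tr}\tau)$ number of copies of $\tau/\operatorname{tr}\tau$. For $s\in[0,1]^{\mathcal I}$, define
$$
\mathcal L_r(s,R)=\Big(\mathcal N\big(x,\tfrac14I_{r-1}\big)\otimes\bigotimes_{(i,j)\in\mathcal I}\mathsf T_{s_{ij}}(\zeta_{ij})\otimes\mathsf P(\tau)\ :\ |h|\le R\Big).
$$
Our main result compares the two experiments at a fixed sample size.

**Theorem 2.1.** *For all $d$ and $R$, there is a constant $C(d,R)$ such that, for every $n$ and every state $\rho$ as above,*
$$
\Delta\big(\mathcal E_n(\rho,R),\mathcal L_r(s,R)\big)\le\frac{C(d,R)}{(n\mu_r)^{1/4}},
\qquad\text{where } s_{ij}=\frac{\mu_i-\mu_j}{\mu_i+\mu_j}.
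$$

Since the constant does not depend on $\rho$, the spectrum may drift. Let $(\rho_n)$ be any sequence of states, with eigenvalues $\mu_{n1}\ge\dots\ge\mu_{nd}$. Along a subsequence, there are $r\ge1$ and $s$ such that
$$
n\mu_{nr}\to\infty,\qquad n\mu_{nj}=O(1)\ \ (j>r),\qquad
\frac{\mu_{ni}-\mu_{nj}}{\mu_{ni}+\mu_{nj}}\to s_{ij}\ \ \big((i,j)\in\mathcal I\big). \tag{2.4}
$$
Let $\bar\rho_n$ be obtained from $\rho_n$ by setting its $d-r$ smallest eigenvalues to zero and renormalizing.

**Theorem 2.2.** *Assume (2.4), possibly along a subsequence, and define $\rho_h$ by (2.1) with $\rho=\bar\rho_n$. There is a constant $c$ such that, for every $R$,*

*(i) for $n$ large, $\mathcal B_n(\rho_n,R)\subset\{\rho_h:|h|\le2(R+c)\}$ and $\{\rho_h:|h|\le R\}\subset\mathcal B_n(\rho_n,R+c)$;*

*(ii) $\Delta(\mathcal E_n(\bar\rho_n,R),\mathcal L_r(s,R))\to0$.*

Each pair $i<j$ of principal components therefore falls into one of four regimes. When $n\mu_{ni}\to\infty$, the pair contributes a classical Gaussian variable, a thermal state or a coherent state, according as $\mu_{nj}/\mu_{ni}$ tends to one, to a point of $(0,1)$, or to zero. When $n\mu_{ni}$ stays bounded, the pair belongs to the Poisson factor.

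If $r<d$, the limit is not equivalent to any Gaussian shift. Two members of a Gaussian shift are exchanged by a reflection, so their relative entropy is symmetric. For $\tau\neq0$, the relative entropy of $\mathsf P(0)$ with respect to $\mathsf P(\tau)$ is $\operatorname{tr}\tau$, whereas the reverse one is infinite. If $r\le d-2$, the Poisson factor is not classical either, since $\mathsf P(\tau)$ and $\mathsf P(\tau')$ commute only when $\tau$ and $\tau'$ do. The result is a quantum analogue of the splitting of classical limit experiments into Gaussian and Poisson parts (Le Cam, 1986).

## 3. The proposed estimators

Theorem 2.1 suggests a rule for a state known to lie in a small ball. Map the data to the limit experiment, read the classical coordinates, measure each oscillator by heterodyning, and estimate $\tau$ from the Poisson factor. The cost of the last step is
$$
\kappa_m=\sup_{t>0}\ \inf_{\hat\tau}\ \sup_{\operatorname{tr}\tau\le t}\mathrm E_{\mathsf P(\tau)}\,d_B^2(\tau,\hat\tau),
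$$
where $\tau$ has order $m$ and the infimum is over all measurements. We set $\kappa_0=0$. For $m=1$, this is the classical problem of estimating the square root of a Poisson mean under quadratic loss.

Define the local minimax risk
$$
m_n(\sigma,R)=\inf_{\hat\rho}\ \sup_{\rho\in\mathcal B_n(\sigma,R)}n\,\mathrm E\,d_B^2(\rho,\hat\rho),
$$
where $\hat\rho$ ranges over all measurements on $n$ copies whose outcomes are states. The next theorem shows that the rule above cannot be improved.

**Theorem 3.1.** *Under (2.4), possibly along a subsequence,*
$$
\lim_{R\to\infty}\liminf_n m_n(\rho_n,R)=\lim_{R\to\infty}\limsup_n m_n(\rho_n,R)=V_r(s),
$$
*where*
$$
V_r(s)=\frac{r-1}4+\sum_{(i,j)\in\mathcal I}\frac{1+s_{ij}}2+\kappa_{d-r}.
$$

To make the rule feasible, the ball must be located from the data. We use the estimator of Pelecanos et al. (2025). A channel due to Tang, Wright and Zhandry (2025) turns $\rho^{\otimes n}$ into $n$ copies of a uniformly random purification of $\rho$ in $\mathbb C^d\otimes\mathbb C^d$. The covariant measurement for pure states then returns a unit vector whose squared overlap with this purification has law Beta$(n+1,d^2-1)$. Take the reduced state of this vector and round it to a finite $n^{-1/2}$-net for $d_B$. This gives a finite-valued estimator $\tilde\rho_n$ with
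$$
\sup_n\sup_\rho\ \mathrm E\big[n^2d_B^4(\rho,\tilde\rho_n)\big]<\infty. \tag{3.1}
$$
The proposed estimators have two stages. The first spends a small fraction of the copies on this pilot. The second applies to the remaining copies a rule that is nearly minimax on a ball around the pilot.

## 4. Minimax risks over the whole state space

Theorem 2.2 covers every possible behaviour of the pilot, so two-stage estimators can be analysed uniformly in $\rho$. Throughout, $d\ge2$. We begin with the relative entropy $D(\rho\|\sigma)=\operatorname{tr}\rho(\log\rho-\log\sigma)$.

**Theorem 4.1.** *With the supremum taken over all states on $\mathbb C^d$,*
$$
\lim_{n\to\infty}\ \frac n{\log n}\ \inf_{\hat\rho}\sup_\rho\ \mathrm E\,D(\rho\|\hat\rho)=\Big\lfloor\frac{d^2}4\Big\rfloor .
$$

The proof explains the constant. Suppose that the eigenvalues behave like $n^{-a_i}$ with $0=a_1\le\dots\le a_d\le1$. Each pair $i<j$ then costs at most $(a_j-a_i+o(1))(\log n)/n$. The total is largest when half of the exponents are zero and the others are one, and states of rank $\lfloor d/2\rfloor$ attain it.

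For the Bures distance, the hardest states are different.

**Theorem 4.2.** *With the supremum taken over all states on $\mathbb C^d$,*
$$
\lim_{n\to\infty}\ n\ \inf_{\hat\rho}\sup_\rho\ \mathrm E\,d_B^2(\rho,\hat\rho)=d-1+\kappa_{d-1}.
$$
*This limit is finite, equals the local minimax risk at a pure state, and is at least $(d-1)(2d+1)/4$.*

If the state is known to be pure, the constant is only $d-1$. When purity is not guaranteed, the neighbourhood of a pure state is as hard as the whole state space, and the difference is due entirely to the Poisson factor. For qubits, the limit is $1+\kappa_1$. This makes exact the link with a classical problem discussed by Acharya and Guţă (2018).

## 5. An optical illustration

Consider two equally bright incoherent sources at positions $(u\pm v)/\sqrt n$ in the plane, with $u$ and $v$ bounded. As in Tsang, Nair and Lu (2016), each detected photon is in the equal mixture of $\phi_\pm=\phi_{(u\pm v)/\sqrt n}$, where $\phi_a(y)=\sqrt{2/\pi}\,e^{-\|y-a\|^2}$.

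We have $\phi_a=e_0+a_1e_1+a_2e_2+O(\|a\|^2)$, with $e_0,e_1,e_2$ orthonormal. The photon state is $XX^*$, where $X$ has columns $(\phi_++\phi_-)/2$ and $(\phi_+-\phi_-)/2$. Up to $O(1/n)$, these columns have coordinates $(1,u/\sqrt n)$ and $(0,v/\sqrt n)$. Hence the state of $n$ photons is within $O(n^{-1/2})$, in trace norm, of the model (2.1) with $d=3$, $r=1$, $z=u$ and $\tau=vv'$.

By Theorem 2.1, the limit is a coherent state with amplitude $u$, tensored with $\mathsf P(vv')$. Ignorance of the centroid $u$ therefore costs nothing asymptotically for inference on $v$, although $u$ is of the same order as the separation. For example, the best level-$\alpha$ test of $v=0$ has limiting power $1-(1-\alpha)e^{-\|v\|^2}$, whether or not $u$ is known. The orientation of the pair is a weak principal direction. All the information about it is carried by a Poisson number of qubits in the pure state $v/\|v\|$.

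## 6. Conclusions and final comments

Letting the spectrum drift leads to a complete list of the local limits of finite-dimensional quantum i.i.d. experiments. The limit is Gaussian exactly when $n$ times the smallest eigenvalue diverges. Completeness of the list is what turns local statements into exact minimax results.

Some limitations remain. The constant in Theorem 4.1 is explicit, but we have no closed form for $\kappa_m$, even when $m=1$. The dimension and the radius are fixed, and we do not claim that the exponent $1/4$ in Theorem 2.1 is optimal. Finally, the procedures act jointly on the copies. It would be interesting to know the corresponding constants for adaptive measurements on single copies.

## Appendix A: Proof of Theorem 2.1

In this appendix, constants in $O(\cdot)$ depend only on $d$ and $R$. Put $\eta=(n\mu_r)^{-1/2}\ge n^{-1/2}$. Since $\Delta\le2$, we may assume that $\eta\le1$.

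We view a matrix $X$ as a vector of $\mathbb C^d\otimes\mathbb C^d$. Left multiplication acts on the first factor, and tracing out the second factor leaves $XX^*$. All operations on the data will act on first factors only.

Let $\mathfrak k$ be the orthogonal complement of $\Psi$, and let $\mathfrak F=\bigoplus_m\operatorname{Sym}^m\mathfrak k$ be its Fock space. Write $a(f)$, $a^*(f)$ and $N$ for the annihilation, creation and number operators, and $d\Gamma$ for second quantization. Coherent vectors are
$$
e(f)=e^{-\|f\|^2/2}\bigoplus_m f^{\otimes m}/\sqrt{m!},
$$
and $[f]$ denotes the state $|e(f)\rangle\langle e(f)|$. As in Butucea, Guţă and Nussbaum (2018), let $J$ be the isometry from $\operatorname{Sym}^n(\mathbb C\Psi\oplus\mathfrak k)$ onto $\{N\le n\}$ defined by
$$
J(\alpha\Psi+f)^{\otimes n}=\bigoplus_{m\le n}\binom nm^{1/2}\alpha^{n-m}f^{\otimes m}.
$$
For $f\in\mathfrak k$, put $\Psi_f=(\Psi+f/\sqrt n)/\sqrt{1+\|f\|^2/n}$. For a matrix $T$, put $T^{(n)}=n^{-1/2}\sum_{k=1}^nT_k$, where $T_k$ acts on the $k$th copy. The first lemma is a quantitative form of the approximation of Holstein and Primakoff (1940).

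**Lemma A.1.** *Let $f\in\mathfrak k$.*

*(i) $\|J\Psi_f^{\otimes n}-e(f)\|\le\|f\|^2/\sqrt n$.*

*(ii) If $\operatorname{tr}\rho T=0$, then, for an absolute constant $C$,*
$$
\Big\|\Big(T^{(n)}-\frac{\langle f,Tf\rangle}{\sqrt n}\Big)J^*e(f)-J^*\big(a^*(T\Psi)+a(T^*\Psi)\big)e(f)\Big\|
\le\frac{\|T\|_\infty\|f\|}{\sqrt n}+C\big(\|T\Psi\|+\|T^*\Psi\|\big)\frac{(1+\|f\|)^3}{n}.
$$

**Proof of Lemma A.1.** (i) Put $\lambda=\|f\|^2/n$. The squared norm is $\sum_m(\sqrt{p_m}-\sqrt{p_m'})^2$, where $p$ is the Binomial$(n,\lambda/(1+\lambda))$ law and $p'$ is the Poisson$(n\lambda)$ law. It is at most their Kullback–Leibler divergence. By data processing, this is at most $n$ times the divergence of Bernoulli$(\lambda/(1+\lambda))$ from Poisson$(\lambda)$. The latter equals $\lambda-\log(1+\lambda)\le\lambda^2/2$.

(ii) Let $q=(1-N/n)_+^{1/2}$, and let $T_\perp$ be the compression to $\mathfrak k$ of left multiplication by $T$. Since $n-N$ copies occupy the vector $\Psi$,
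$$
T^{(n)}J^*=J^*\big(a^*(T\Psi)\,q+q\,a(T^*\Psi)+n^{-1/2}d\Gamma(T_\perp)\big).
$$
We have $0\le1-q\le N/n$ and $\|(N+1)^{3/2}e(f)\|\le C(1+\|f\|)^3$. Replacing $q$ by one therefore costs at most the second term of the bound. Finally, $d\Gamma(T_\perp)e(f)=a^*(T_\perp f)e(f)$, whence $\|(d\Gamma(T_\perp)-\langle f,Tf\rangle)e(f)\|=\|T_\perp f\|$. $\square$

Both $z$ and $\tau$ put copies in the kernel of $\rho$, and counting these copies would destroy the phase of $z$. We first move $z$ to auxiliary oscillators, by a coupling similar to the one used for qubits by Guţă, Janssens and Kahn (2008).

**Lemma A.2.** *For $h=(g,z,\tau)$, let $h^\circ=(g,0,\tau)$, and let $[z]$ be the coherent state of $r(d-r)$ oscillators with amplitudes $z_{ji}$. There is a unitary $S_n$, not depending on $h$, such that, for $|h|\le R$,*
$$
\big\|S_n(\rho_h^{\otimes n}\otimes[0])S_n^*-\rho_{h^\circ}^{\otimes n}\otimes[z]\big\|_1=O(\eta).
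$$

**Proof of Lemma A.2.** Let $E_{ij}$ denote the matrix units. For $i\le r<j$, let $b_{ji}$ be the annihilation operator of the corresponding oscillator, and put $c_{ji}=(E_{ij}/\sqrt{\mu_i})^{(n)}$ and $a_{ji}=a(E_{ji})$. Define
$$
G_n=\sum(b_{ji}^*c_{ji}-b_{ji}c_{ji}^*),\qquad G=\sum(b_{ji}^*a_{ji}-b_{ji}a_{ji}^*).
$$
The operator $G_n$ conserves the number of quanta plus the number of copies in the kernel of $\rho$. It is thus a direct sum of finite skew-Hermitian blocks, and $S_n=\exp(\pi G_n/2)$ is unitary.

Let $H_t$ be the matrix $H$ of (2.1) with $z$ replaced by $z\cos t$. The vector $\xi_t=e(H_t)\otimes e(z\sin t)$ satisfies $\dot\xi_t=G\xi_t$. For $T=E_{ij}/\sqrt{\mu_i}$, we have $T\Psi=0$, $T^*\Psi=E_{ji}$ and $\|T\|_\infty/\sqrt n\le\eta$. Apply Lemma A.1(ii) to $T$ and $T^*$. The scalar term there is $O(\eta)$, and $b_{ji}$ and $b_{ji}^*$ map $e(z\sin t)$ to vectors of norm at most $1+R$. Hence
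$$
\Big\|\frac d{dt}J^*\xi_t-G_nJ^*\xi_t\Big\|=O(\eta).
$$
Integrating the derivative of $e^{-tG_n}J^*\xi_t$ gives $\|S_nJ^*\xi_0-J^*\xi_{\pi/2}\|=O(\eta)$. By Lemma A.1(i),
$$
\|S_n(X_h^{\otimes n}\otimes e(0))-X_{h^\circ}^{\otimes n}\otimes e(z)\|=O(\eta).
$$
Tracing out the second factors completes the proof. $\square$

Let $\sigma_g$ be the $r\times r$ state proportional to $(\psi+g/\sqrt n)(\psi+g/\sqrt n)^*$.

**Lemma A.3.** *On $\{|h|\le R\}$, the experiments $(\rho_{h^\circ}^{\otimes n})$ and $(\sigma_g^{\otimes n}\otimes\mathsf P(\tau))$ are at Le Cam distance $O(n^{-1/2})$.*

**Proof of Lemma A.3.** Put $t=\operatorname{tr}\tau$ and $p=t/(n+|h^\circ|^2)$. Then $\rho_{h^\circ}=(1-p)\sigma_g\oplus p\,\tau/t$, the second block being zero if $t=0$. The Binomial$(n,p)$ and Poisson$(t)$ laws are at total variation distance at most $np^2+|np-t|=O(1/n)$.

In one direction, measure on each copy whether it lies in the support or in the kernel of $\rho$. Set aside the $m$ copies found in the kernel, and replace them with copies of $\sigma_0$. Since $\|\sigma_g^{\otimes m}-\sigma_0^{\otimes m}\|_1=O(m/\sqrt n)$ and $\mathrm E\,m\le R^2$, the error is $O(n^{-1/2})$.

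In the other direction, read the number $m$ of copies in $\mathsf P(\tau)$. If $m\le n$, substitute them for $m$ of the copies of $\sigma_g$, chosen uniformly at random. Otherwise output a fixed state. If $m$ were Binomial$(n,p)$, the output would be exactly $\rho_{h^\circ}^{\otimes n}$. The error is therefore $O(1/n)$. $\square$

It remains to treat $\sigma_g$. Let
$$
\Phi_g=\mathcal N(x,\tfrac14I_{r-1})\otimes\bigotimes_{i<j\le r}\mathsf T_{s_{ij}}(\zeta_{ij}),
$$
and let $\mathcal M$ be the algebra on which these states live. The forward channel below is a measurement coupling of the type of Arthurs and Kelly (1965). The backward channel is a Gaussian analogue of random purification.

**Lemma A.4.** *On $\{\|g\|\le R\}$, the experiments $(\sigma_g^{\otimes n})$ and $(\Phi_g)$ are at Le Cam distance $O(\sqrt\eta)$.*

**Proof of Lemma A.4.** We may take $d=r\ge2$, so that $\Psi=\psi$. Write $\sigma_f=\Psi_f\Psi_f^*$ for any $f\in\mathfrak k$, and put $\varepsilon=\sqrt\eta$.

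*Weyl operators.* The unitaries $W(f)=\exp i(a(f)+a^*(f))$ satisfy
$$
W(f)W(f')=e^{-i\operatorname{Im}\langle f,f'\rangle}W(f+f'),\qquad
\langle e(g),W(f)e(g)\rangle=e^{2i\operatorname{Re}\langle f,g\rangle-\|f\|^2/2}. \tag{A.1}
$$
For $f,f'\in\mathcal K$ with coordinates $(x,\zeta)$ and $(x',\zeta')$, direct computation gives
$$
\operatorname{Im}\langle f,f'\rangle=\sum_{i<j}s_{ij}\operatorname{Im}(\bar\zeta_{ij}\zeta'_{ij}).
$$
Define $w(f)\in\mathcal M$ as the tensor product of the following factors:

- $e^{2i\,x\cdot y}$ for the real Gaussian variable $y$;
- $e^{2i\operatorname{Re}(\bar\zeta_{ij}Y)}$ for each complex classical variable $Y$;
- $\exp i\sqrt{s_{ij}}(\bar\zeta_{ij}a+\zeta_{ij}a^*)$ for each oscillator.

The operators $w(f)$ generate $\mathcal M$ and obey the first relation in (A.1). Moreover, $\Phi_g(w(f))$ is given by the second formula in (A.1).

We use the following consequence of the Stone–von Neumann theorem. Let $(w'(f))_{f\in\mathcal K}$ be a strongly continuous family of unitaries obeying the same relation. Suppose that the generators attached to the classical coordinates have an absolutely continuous joint spectral measure. Then $w(f)\mapsto w'(f)$ extends to a normal representation of $\mathcal M$, and so defines a channel. Taking $w'=W$ gives a channel that maps $[g]$ to $\Phi_g$ for all $g\in\mathcal K$.

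Let $u$ be a centred Gaussian vector in $\mathcal K$ with covariance $\varepsilon/4$ times the identity. We claim that
$$
\|\mathrm E\,[g+u]-[g]\|_1=O(\varepsilon),\qquad \|\mathrm E\,\Phi_{g+u}-\Phi_g\|_1=O(\varepsilon). \tag{A.2}
$$
The second bound follows from the first, in which a displacement reduces matters to $g=0$. Let $e_\pm=(e(u)\pm e(-u))/2$. Then $([u]+[-u])/2=|e_+\rangle\langle e_+|+|e_-\rangle\langle e_-|$. Both $\|e_+-e(0)\|$ and $\|e_-\|^2$ are $O(\|u\|^2)$, which proves (A.2).

*From the copies to the Gaussian state.* Let $\chi\ge0$ be such that $\chi^2$ is the centred Gaussian density on $\mathcal K$ with covariance $1/(4\varepsilon)$ times the identity. For $p=A\psi\in\mathcal K$, put
$$
U_n(p)=\exp\Big(iA^{(n)}-\frac{i\operatorname{tr}\rho A^3}{3\sqrt n}\Big).
$$
The map $\xi\mapsto\chi(\cdot)U_n(\cdot)\xi$ is an isometry from the space of the $n$ copies into its tensor product with $L^2(\mathcal K)$. Apply it and discard the copies. Then apply the channel defined by
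$$
(w'(f)\phi)(p)=e^{-i\operatorname{Im}\langle p,f\rangle}\phi(p+f),\qquad \phi\in L^2(\mathcal K).
$$
These unitaries obey the first relation in (A.1). Along the classical coordinates they are translations, so the spectral condition holds.

The vector $W(tp)e(g)$ equals $e(f_t)$ up to a phase, where $f_t=g+itp$. We have $\|A\|_\infty/\sqrt n\le\eta\|p\|$ and, for $0\le t\le1$,
$$
\langle f_t,Af_t\rangle=t^2\operatorname{tr}\rho A^3+O\big(\|A\|_\infty(1+\|p\|)\big).
$$
By Lemma A.1(ii), the vector $\xi_t=J^*W(tp)e(g)$ therefore satisfies
$$
\Big\|\dot\xi_t-i\Big(A^{(n)}-\frac{t^2\operatorname{tr}\rho A^3}{\sqrt n}\Big)\xi_t\Big\|=O(\gamma(p)),\qquad
\gamma(p)=\eta(1+\|p\|)^2+\frac{(1+\|p\|)^4}n .
$$
Integration gives $\|\xi_1-U_n(p)\xi_0\|=O(\gamma(p))$. Lemma A.1(i) bounds both $\|\xi_0-\Psi_g^{\otimes n}\|$ and the distance from $e(f_1)$ to the range of $J$. We obtain
$$
\|JU_n(p)\Psi_g^{\otimes n}-W(p)e(g)\|=O(\gamma(p)).
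$$
The norm of $\gamma$ in $L^2(\chi^2)$ is $O(\eta/\varepsilon+\eta^2/\varepsilon^2)=O(\varepsilon)$. Up to $O(\varepsilon)$, the output is thus the state induced on $\mathcal M$ by the vector $\Xi(p)=\chi(p)W(p)e(g)$. Since $(w'(f)\Xi)(p)=\chi(p+f)W(p)W(f)e(g)$,
$$
\langle\Xi,w'(f)\Xi\rangle=\Phi_g(w(f))\int\chi(p)\chi(p+f)\,dp=\Phi_g(w(f))\,e^{-\varepsilon\|f\|^2/2}.
$$
The induced state is therefore $\mathrm E\,\Phi_{g+u}$. By (A.2), the total error is $O(\varepsilon)$.

*From the Gaussian state to the copies.* Equip $\mathfrak k$ with the real inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$, and let $\Pi$ be the orthogonal projection onto $\mathcal K$. The complement of $\mathcal K$ is
$$
\mathcal K^\perp=\{i\psi B:\ B=B^*,\ \operatorname{tr}\rho B=0\},
$$
because $\operatorname{tr}\psi A\psi B$ is real and the dimensions match. Put
$$
\omega(f,f')=\operatorname{Im}\langle f,f'\rangle-\operatorname{Im}\langle\Pi f,\Pi f'\rangle,\qquad
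Q(f)=\varepsilon\|\Pi f\|^2+\frac2\varepsilon\|f-\Pi f\|^2 .
$$
Let $\alpha=\|\Pi f\|$ and $\beta=\|f-\Pi f\|$, and define $\alpha',\beta'$ likewise. Then
$$
|\omega(f,f')|\le\alpha\beta'+\beta\alpha'+\beta\beta'\le\sqrt{Q(f)Q(f')},
$$
since the matrix with rows $(0,1/\sqrt2)$ and $(1/\sqrt2,\varepsilon/2)$ has norm at most one.

This inequality is the condition for the existence of a quasi-free state (Petz, 1990, Chapter 3). It provides a strongly continuous family of unitaries $w''(f)$ and a unit vector $\Omega$ such that
$$
w''(f)w''(f')=e^{-i\omega(f,f')}w''(f+f'),\qquad\langle\Omega,w''(f)\Omega\rangle=e^{-Q(f)/2}.
$$
The unitaries $w(\Pi f)\otimes w''(f)$ obey the first relation in (A.1) on all of $\mathfrak k$. By the Stone–von Neumann theorem, they define a normal representation of the bounded operators on $\mathfrak F$. Evaluating the second factor in $\Omega$ gives a channel from states on $\mathcal M$ to states on $\mathfrak F$.

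The image of $\Phi_g$ under this channel gives $W(f)$ the expectation
$$
e^{2i\operatorname{Re}\langle f,g\rangle-\|f\|^2/2}\;e^{-\varepsilon\alpha^2/2}\;e^{-(2/\varepsilon-1)\beta^2/2}.
$$
This image is therefore $\mathrm E\,[g+u+v]$, where $v$ is an independent centred Gaussian vector in $\mathcal K^\perp$ with covariance $(2/\varepsilon-1)/4$ times the identity.

Next apply the channel $\Lambda$ that sends a state $\varphi$ to the partial trace of $J^*\varphi J$ over the second factors, plus $\operatorname{tr}((1-JJ^*)\varphi)\,\rho^{\otimes n}$. By Lemma A.1(i),
$$
\|\Lambda[f]-\sigma_f^{\otimes n}\|_1\le2\|f\|^2/\sqrt n. \tag{A.3}
$$

The noise $v=i\psi B$ is large, but to first order it only changes the purification. Indeed, $\|B\|_\infty\le\|v\|/\sqrt{\mu_r}$, so that
$$
\Big\|\Big(\psi+\frac f{\sqrt n}\Big)e^{iB/\sqrt n}-\Big(\psi+\frac{f+v}{\sqrt n}\Big)\Big\|\le\frac{\|v\|(\|v\|/2+\|f\|)}{n\sqrt{\mu_r}} .
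$$
Both vectors have norm at least one, so normalizing them does not increase their distance. They then purify $\sigma_f$ and $\sigma_{f+v}$. Unit vectors at distance $\delta$ have $n$th tensor powers at trace-norm distance at most $2\sqrt n\,\delta$. Hence
$$
\|\sigma_{f+v}^{\otimes n}-\sigma_f^{\otimes n}\|_1\le\eta\|v\|(\|v\|+2\|f\|). \tag{A.4}
$$
Now $\eta\,\mathrm E\|v\|^2=O(\varepsilon)$. By (A.3), (A.4), (A.3), (A.2) and (A.3), in that order, consecutive states in the list
$$
\Lambda\,\mathrm E[g+u+v],\quad \mathrm E\,\sigma_{g+u+v}^{\otimes n},\quad \mathrm E\,\sigma_{g+u}^{\otimes n},\quad\Lambda\,\mathrm E[g+u],\quad\Lambda[g],\quad\sigma_g^{\otimes n}
$$
differ by $O(\varepsilon)$ in trace norm. $\square$

**Proof of Theorem 2.1.** Lemma A.2 provides channels in both directions between $(\rho_h^{\otimes n})$ and $(\rho_{h^\circ}^{\otimes n}\otimes[z])$. One appends the vacuum and applies $S_n$. The other applies $S_n^*$ and discards the oscillators. Lemma A.3 then replaces $\rho_{h^\circ}^{\otimes n}$ by $\sigma_g^{\otimes n}\otimes\mathsf P(\tau)$, and Lemma A.4 replaces $\sigma_g^{\otimes n}$ by $\Phi_g$. Since $s_{ij}=1$ for $j>r$, the family $(\Phi_g\otimes[z]\otimes\mathsf P(\tau))$ is $\mathcal L_r(s,R)$. The errors add up to $O(\sqrt\eta)$. $\square$

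## Appendix B: Proofs of Theorems 2.2 and 3.1

We need the local form of the Bures distance. Define the metric
$$
\ell(h,h')=\big(\|g-g'\|^2+\|z-z'\|^2+d_B^2(\tau,\tau')\big)^{1/2},
$$
and note that $\ell(h,0)=|h|$.

**Lemma B.1.** *(i) We have $\sqrt n\,d_B(\rho,\rho_h)\le|h|$. If $n\ge R^2$, every state in $\mathcal B_n(\rho,R)$ equals some $\rho_h$ with $|h|\le2R$.*

*(ii) For $|h|,|h'|\le R$, we have $n\,d_B^2(\rho_h,\rho_{h'})=\ell^2(h,h')+O(\eta)$, with a constant depending only on $d$ and $R$.*

**Proof of Lemma B.1.** (i) The first claim follows from $\|X_h-\Psi\|\le|h|/\sqrt n$. For the second, let $\sigma\in\mathcal B_n(\rho,R)$. By polar decomposition, $\sigma=XX^*$ with $\Psi X\ge0$, and
$$
F:=\operatorname{tr}\Psi X=1-d_B^2(\rho,\sigma)/2\ge1/2.
$$
Since $\Psi X$ is Hermitian, the upper right block of $X$ vanishes, and its upper left block is a Hermitian matrix times $\psi$. Multiplying $X$ on the right by a unitary $\operatorname{diag}(I_r,V)$ makes its lower right block positive semidefinite. Then $H=\sqrt n(X/F-\Psi)$ is orthogonal to $\Psi$ and has the form (2.1). Moreover, $\|H\|^2=n(F^{-2}-1)\le4R^2$.

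(ii) Up to $O(n^{-1/2})$, the quantity $n\,d_B^2(\rho_h,\rho_{h'})$ is the minimum over unitary $U$ of
$$
\|\sqrt n\,\Psi(I-U)+H-H'U\|^2 .
$$
Taking $U=\operatorname{diag}(I_r,V)$ gives the upper bound.

For the lower bound, let $U$ be optimal, and let $\Gamma$ consist of the first $r$ rows of $I-U$. Then $\sqrt n\,\|\psi\Gamma\|=O(1)$, so that $\|\Gamma\|=O(\eta)$. By unitarity, $U=\operatorname{diag}(I_r,V)+O(\eta)$ for some unitary $V$. Put $M=H-H'\operatorname{diag}(I_r,V)$, so that $\|M\|\ge\ell(h,h')$. It suffices to show that $\operatorname{Re}\langle M,\sqrt n\,\Psi(I-U)\rangle=O(\eta)$.

Write $g-g'=A\psi$, and let $U_{11}$ be the upper left block of $U$. We have $\Gamma\Gamma^*=2I_r-U_{11}-U_{11}^*$. The real inner product thus equals
$$
\sqrt n\,\operatorname{Re}\operatorname{tr}\psi A\psi(I_r-U_{11})=\frac{\sqrt n}2\operatorname{tr}\big((\psi\Gamma)^*(g-g')\Gamma\big)=O(\eta).\qquad\square
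$$

**Proof of Theorem 2.2.** We have $d_B^2(\rho_n,\bar\rho_n)\le2\sum_{j>r}\mu_{nj}\le c^2/n$ for some $c$. Part (i) then follows from Lemma B.1(i).

By Theorem 2.1, part (ii) only requires that the experiment $(\mathsf T_s(\zeta):|\zeta|\le R)$ be continuous in $s$ for $\Delta$. On $(0,1]$, the definition of $\mathsf T_s(\zeta)$ as a mixture of coherent states shows that it is jointly continuous in $(s,\zeta)$ in trace norm.

As $s\to0$, the laws $\mathcal{CN}(\zeta,(1\pm s)/2)$ approach $\mathsf T_0(\zeta)$ in total variation, uniformly in $\zeta$. The law with the plus sign is obtained from $\mathsf T_s(\zeta)$ by a measurement, by (2.3). Conversely, $\mathsf T_s(\zeta)$ is obtained from the law with the minus sign by a preparation. This proves continuity at zero. $\square$

**Proof of Theorem 3.1.** Let $v_r(s,R)$ be the minimax risk of $\mathcal L_r(s,R)$ for the loss $\ell^2$. An estimate at distance more than $2R$ from the centre of a ball of radius $R$ is improved by replacing it with the centre. We may therefore assume $|\hat h|\le2R$ in $\mathcal L_r(s,R)$. For $n\ge4R^2$, Lemma B.1(i) likewise lets us assume $\hat\rho=\rho_{\hat h}$ with $|\hat h|\le4R$ in $\mathcal E_n(\rho,R)$. Estimators may be taken finite-valued, at an arbitrarily small cost.

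The losses are now bounded, so Theorem 2.1 and Lemma B.1(ii) give
$$
\inf_{\hat\rho}\sup_{|h|\le R}n\,\mathrm E\,d_B^2(\rho_h,\hat\rho)=v_r(s,R)+O\big((n\mu_r)^{-1/4}\big), \tag{B.1}
$$
with $s$ as in Theorem 2.1. By the preceding proof, $v_r(s,R)$ is continuous in $s$. In view of Theorem 2.2(i), it remains to show that $v_r(s,R)$ increases to $V_r(s)$ as $R\to\infty$. The rule described in Section 3, together with (2.3), gives $v_r(s,R)\le V_r(s)$.

For the converse, use a product prior. Each coordinate of $x$ is $\mathcal N(0,\lambda)$, each $\zeta_{ij}$ is $\mathcal{CN}(0,\lambda)$, and $\tau$ has a finitely supported prior $\pi$. For the estimation of one component, the other factors form an ancilla that does not depend on that component. The Bayes risk is therefore at least the sum of the separate Bayes risks.

The Bayes risk of each Gaussian factor is $\lambda\nu/(\lambda+\nu)$, where $\nu=1/4$ for a coordinate of $x$ and $\nu=(1+s_{ij})/2$ for $\zeta_{ij}$. For oscillators, this is the Bayes optimality of heterodyning under circular Gaussian priors and quadratic loss (Yuen and Lax, 1973).

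On the other hand, an estimator with $|\hat h|\le2R$ has Bayes risk at most its maximal risk on $\{|h|\le R\}$ plus $\mathrm E[9|h|^2;|h|>R]$. Letting $R\to\infty$ and then $\lambda\to\infty$ yields
$$
\lim_{R\to\infty}v_r(s,R)\ge\frac{r-1}4+\sum_{\mathcal I}\frac{1+s_{ij}}2+b(\pi),
$$
where $b(\pi)$ is the Bayes risk in the Poisson factor.

Finally, $\sup_\pi b(\pi)=\kappa_{d-r}$. Indeed, on $\{\operatorname{tr}\tau\le t\}$, the risks of estimators with $\operatorname{tr}\hat\tau\le4t$ are equicontinuous in $\tau$. The minimax risk is thus the supremum of the minimax risks over finite subsets. On a finite set, the risk vectors form a convex set, so the minimax risk equals the largest Bayes risk. $\square$

## Appendix C: Proofs of Theorems 4.1–4.2

The proof of Theorem 4.1 uses the following bounds. A similar comparison appears in Flammia and O'Donnell (2024).

**Lemma C.1.** *Let $\rho=\sum_i p_iu_iu_i^*$ and $\sigma=\sum_jq_jv_jv_j^*$ be states, with decreasing eigenvalues. Then*
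$$
D(\rho\|\sigma)=\sum_{i,j}|\langle v_j,u_i\rangle|^2\Big(p_i\log\frac{p_i}{q_j}-p_i+q_j\Big)\ge\|\sqrt\rho-\sqrt\sigma\|^2, \tag{C.1}
$$
*and every term of the sum is nonnegative. If $\sigma>0$, then*
$$
D(\rho\|\sigma)\le\sum_{i,j}\big|\langle v_j,(\sqrt\rho-\sqrt\sigma)u_i\rangle\big|^2\Big(2+\log_+\frac{p_i}{q_j}\Big). \tag{C.2}
$$

**Proof of Lemma C.1.** The identity in (C.1) follows from the spectral decompositions. We have $\langle v_j,(\sqrt\rho-\sqrt\sigma)u_i\rangle=(\sqrt{p_i}-\sqrt{q_j})\langle v_j,u_i\rangle$. With $t=\sqrt{p_i/q_j}$, the claims thus reduce to
$$
(t-1)^2\le2t^2\log t-t^2+1\le(t-1)^2(2+2\log_+t).
$$
The first inequality is $t\log t\ge t-1$. In the second, the right side minus the left side vanishes at $t=1$. Its derivative is $4(t-1-t\log t)\le0$ for $t<1$. For $t>1$, it is $6t-8+2/t-4\log t\ge2t+2/t-4\ge0$. $\square$

We also use the inequality $\|\sqrt\rho-\sqrt\sigma\|\le\sqrt2\,d_B(\rho,\sigma)$ of Araki and Yamagami (1981).

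**Proof of Theorem 4.1.** *Lower bound.* Let $r=\lfloor d/2\rfloor$ and $\mu_1=\dots=\mu_r=1/r$. Consider the states $\rho_z=\rho_{(0,z,0)}$ with $\|z\|\le R$. They have rank $r$, and their positive eigenvalues are $1/r+o(1)$. The lower left block of the projection $\Pi_z$ onto the range of $\rho_z$ is $\sqrt{r/n}\,z+O(1/n)$.

Given an estimate $\sigma$, let $\Pi^\sigma$ project onto its $r$ leading eigenvectors. Let $\hat z$ be the point of $\{\|z\|\le R\}$ nearest to $\sqrt{n/r}$ times the lower left block of $\Pi^\sigma$. We claim that, uniformly in $z$ and $\sigma$,
$$
\frac n{\log n}D(\rho_z\|\sigma)\ge\|\hat z-z\|^2-o(1). \tag{C.3}
$$
This is trivial if the left side exceeds $4R^2$. Otherwise, (C.1) and Weyl's inequality show that the $d-r$ smallest eigenvalues of $\sigma$ are at most $4R^2(\log n)/n$. Keeping only the terms $i\le r<j$ in (C.1) gives
$$
D(\rho_z\|\sigma)\ge(1-o(1))\frac{\log n}r\|(I-\Pi^\sigma)\Pi_z\|^2=(1-o(1))\frac{\log n}{2r}\|\Pi^\sigma-\Pi_z\|^2 .
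$$
The two off-diagonal blocks of $\Pi^\sigma-\Pi_z$ now yield (C.3).

By Theorem 2.1, the lower limit of the normalized minimax risk is at least the minimax quadratic risk for the coherent states $[z]$ with $\|z\|\le R$. As in the proof of Theorem 3.1, this risk tends to $r(d-r)=\lfloor d^2/4\rfloor$ as $R\to\infty$.

*Local upper bound.* Fix $R\ge1$. For a state $\sigma$, let $m_n^D(\sigma,R)$ be the minimax risk on $\mathcal B_n(\sigma,R)$ for the loss $(n/\log n)D$, among estimators such that
$$
\hat\rho\ge I/(2n),\qquad\hat\rho\in\mathcal B_n(\sigma,d(R+2)). \tag{C.4}
$$
For $n\ge d$, the constant estimator $(1-d/n)\sigma+I/n$ qualifies. We show that
$$
\limsup_n\ \sup_\sigma\ m_n^D(\sigma,R)\le\lfloor d^2/4\rfloor. \tag{C.5}
$$

It is enough to consider centres $\rho_n$ along a subsequence satisfying (2.4). Let $\mu_i$ be the eigenvalues of $\bar\rho_n$. Passing to a further subsequence, assume that $\log(1/\mu_i)/\log n\to a_i$ for $i\le r$. Put $a_j=1$ for $j>r$, so that $0=a_1\le\dots\le a_d\le1$.

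In the coordinates (2.1) at $\bar\rho_n$, the centre is $\rho_{(0,0,\tau_n)}$ with $\tau_n$ bounded. By Lemma B.1, for large $n$, each state of the ball is some $\rho_h$ with $h$ bounded and $|\zeta_{ij}|\le R+1$.

Apply the channel of Theorem 2.1, and obtain the variables (2.3) for $(i,j)\in\mathcal I$. Project each of them onto the disc of radius $R+1$, and call the result $\hat\zeta_{ij}$. Uniformly on the ball,
$$
\mathrm E|\hat\zeta_{ij}-\zeta_{ij}|^2\le1+o(1).
$$
Let $\hat h$ have coordinates $x=0$, $\hat\zeta$ and $\tau_n+I$, and put $\hat\rho=\rho_{\hat h}$. Inverting the triangular matrix $X_{\hat h}$ gives $\|X_{\hat h}^{-1}\|_\infty\le(1+o(1))\sqrt n$. Together with Lemma B.1(ii), this shows that (C.4) holds for large $n$.

Put $Y_h=\sqrt n(\sqrt{\rho_h}-\Psi)$. The matrices $Y_h$ and $Y_{\hat h}$ are bounded. By Weyl's inequality and (C.4), the eigenvalues $p_i$ of $\rho_h$ and $q_j$ of $\hat\rho$ satisfy
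$$
\log_+(p_i/q_j)\le\big((a_j-a_i)_++o(1)\big)\log n .
$$
Let $\Pi_k$ and $\hat\Pi_k$ project onto the $k$ leading eigenvectors of $\rho_h$ and $\hat\rho$. Since $(a_j-a_i)_+=\sum_{i\le k<j}(a_{k+1}-a_k)$, inequality (C.2) gives
$$
\frac n{\log n}D(\rho_h\|\hat\rho)\le\sum_{k=1}^{d-1}(a_{k+1}-a_k)\big\|(I-\hat\Pi_k)(Y_h-Y_{\hat h})\Pi_k\big\|^2+o(1). \tag{C.6}
$$

Suppose that $a_{k+1}>a_k$. Then $k\le r$ and $\mu_{k+1}/\mu_k\to0$, so that $\sqrt n(\sqrt{\mu_k}-\sqrt{\mu_{k+1}})\to\infty$. The matrices $\sqrt{\rho_h}$ and $\sqrt{\hat\rho}$ are within $O(n^{-1/2})$ of $\Psi$. By the Davis–Kahan theorem, $\Pi_k$ and $\hat\Pi_k$ converge uniformly to the projection onto the first $k$ coordinates.

For $i\le k<j$, compare the $(j,i)$ entry of $\rho_h=(\Psi+Y_h/\sqrt n)^2$ with (2.2). This gives
$$
(\sqrt{\mu_i}+\sqrt{\mu_j})(Y_h)_{ji}=\sqrt{\mu_i+\mu_j}\;\zeta_{ij}+O(n^{-1/2}).
$$
Since $\mu_j/\mu_i\to0$ and $n\mu_i\to\infty$, we get $(Y_h)_{ji}=\zeta_{ij}+o(1)$, and likewise for $\hat h$. The expectation of the right side of (C.6) is therefore at most
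$$
\sum_{k=1}^{d-1}(a_{k+1}-a_k)\,k(d-k)+o(1)\le\lfloor d^2/4\rfloor+o(1).
$$
This proves (C.5).

*Global upper bound.* Fix $\delta\in(0,1)$, and compute the pilot $\tilde\rho$ from $\lceil\delta n\rceil$ copies. To the remaining $n'$ copies, apply an estimator that satisfies (C.4), with $n'$ and $\tilde\rho$ in place of $n$ and $\sigma$, and whose maximal risk on the ball is within $1/n$ of $m_{n'}^D(\tilde\rho,R)$.

Put $Z=\sqrt{n'}\,d_B(\rho,\tilde\rho)$. By (3.1), $\mathrm EZ^4\le C_\delta$, uniformly in $\rho$ and $n$. On the event $\{Z>R\}$, (C.2) and (C.4) bound the normalized loss by $C_dZ^2$. Hence
$$
\frac{n'}{\log n'}\,\mathrm E\,D(\rho\|\hat\rho)\le\sup_\sigma m_{n'}^D(\sigma,R)+\frac1n+\frac{C_dC_\delta}{R^2}.
$$
Use (C.5), and let $n\to\infty$, then $R\to\infty$, then $\delta\to0$. $\square$

**Proof of Theorem 4.2.** Let $\mathbf 1$ be the array with all entries equal to one, and put $V_r=V_r(\mathbf 1)$. Then $V_r(s)\le V_r$ for all $s$. Moreover,
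$$
V_1=d-1+\kappa_{d-1},\qquad V_d=(d-1)(2d+1)/4 .
$$
Theorem 3.1 at a fixed pure state shows that the lower limit in the theorem is at least $V_1$. By (3.1), $V_1$ is finite.

We next show that $V_r\le V_1$ for $r\ge2$. Fix $R$ and $L>1$. Let $\rho_n$ be diagonal of rank $r$, with $\mu_{ni}=L^{r+1-i}/n$ for $2\le i\le r$. Then $n\mu_{nr}=L$, and, for large $n$, all the $s_{ij}$ are at least $(L-1)/(L+1)$.

The single-copy states of $\mathcal E_n(\rho_n,R)$ lie in $\mathcal B_n(E_{11},R')$ for some $R'$ not depending on $n$. Theorem 3.1 at the pure state $E_{11}$, together with (B.1), gives
$$
V_1\ge\inf\Big\{v_r(s,R):\ \min_{\mathcal I}s_{ij}\ge\frac{L-1}{L+1}\Big\}-O(L^{-1/4}),
$$
where the constant depends only on $d$ and $R$. Letting $L\to\infty$ and then $R\to\infty$ yields $V_1\ge V_r$. The case $r=d$ is the last claim of the theorem.

Every sequence of centres has a subsequence satisfying (2.4). Theorem 3.1 therefore gives $\limsup_n\sup_\sigma m_n(\sigma,R)\le V_1$ for each $R$. Use the two-stage scheme of the previous proof, with a second stage that is within $1/n$ of minimax on $\mathcal B_{n'}(\tilde\rho,R)$ and takes its values in $\mathcal B_{n'}(\tilde\rho,2R)$. On $\{Z>R\}$, the normalized loss is at most $9Z^2$. Hence
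$$
n'\,\mathrm E\,d_B^2(\rho,\hat\rho)\le\sup_\sigma m_{n'}(\sigma,R)+\frac1n+\frac{9C_\delta}{R^2}.
$$
Letting $n\to\infty$, then $R\to\infty$, then $\delta\to0$ shows that the upper limit is at most $V_1$. $\square$
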